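# Towards Schinzel's conjecture on lacunary polynomials: the reciprocal case

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1965 Schinzel conjectured that the non-cyclotomic factors of $F(t^{a_1},\dots,t^{a_r})$ come from finitely many factorizations in $r$ variables. The conjecture is known for non-reciprocal $F$ and is open for reciprocal $F$. We prove it for every $F$ when $a$ stays away from finitely many hyperplanes, and in full for bivariate $F$ with cyclotomic edge polynomials. For $F(t,t^N)$ we prove it with at most $O(\log\log X)$ exceptions $N\le X$. As an application, trace field degrees of Dehn fillings of a one-cusped hyperbolic manifold grow linearly, which was known only under Lehmer's conjecture. We also replace the exponential irreducibility thresholds for polynomials with a large gap by a polynomial one.

## 1. Introduction

Irreducibility is always over $\mathbb Q$, in a ring of Laurent polynomials. Let $r\ge2$ and $x=(x_1,\dots,x_r)$. An irreducible Laurent polynomial is *cyclotomic* if it divides $x^c-1$ for some $c\ne0$. For nonzero $f\in\mathbb Q[t^{\pm1}]$, let $f^{\rm nc}$ be $f$ with its cyclotomic factors removed.

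Fix an irreducible, non-cyclotomic $F\in\mathbb Q[x^{\pm1}]$. For $a\in\mathbb Z^r$ write $F(t^a)=F(t^{a_1},\dots,t^{a_r})$, let $|a|$ be the maximum norm, and put
$$\lambda(a)=\min\{|c|:\ c\in\mathbb Z^r\setminus\{0\},\ \langle c,a\rangle=0\}.$$
For a nonsingular integer matrix $M$ with columns $b_1,\dots,b_r$, put $F_M(y)=F(y_1^{b_1}\cdots y_r^{b_r})$. This polynomial is squarefree, and $F_M(t^b)=F(t^{Mb})$.

We say that $M$ *explains* $a$ if $a=Mb$ with $b\in\mathbb Z^r$, and the polynomials $P(t^b)^{\rm nc}$, as $P$ runs over the irreducible factors of $F_M$, are irreducible and pairwise coprime. They then give the complete factorization of $F(t^a)^{\rm nc}$.

**Conjecture** (Schinzel [S1]; see [AS, Conjecture 2.1]). *There are a finite set $\Omega$ of matrices and a number $\lambda_0$ such that every $a$ with $\lambda(a)\ge\lambda_0$ is explained by some $M\in\Omega$.*

### Previous results

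Call $F$ *reciprocal* if $F(x^{-1})$ is a unit times $F(x)$.

* Schinzel proved the conjecture for non-reciprocal $F$, using a trick of Ljunggren and a theorem of Bombieri and Zannier [S2; S4, Chapter 6]. The trick cannot separate reciprocal factors. Amoroso and Sombra [AS] proved a function field analogue and record the general conjecture as open; see also [Fi].
* The polynomials that arise in hyperbolic geometry are typically reciprocal. Assuming Lehmer's conjecture, Filaseta and Garoufalidis [FG, Theorem 1.3] proved that $(t^b+t^{-b}-t^a-t^{-a}-1)^{\rm nc}$ is irreducible when $a/b$ or $b/a$ is large.
* Also assuming Lehmer's conjecture, Garoufalidis and Jeon [GJ] proved that trace field degrees of Dehn fillings grow linearly. Dimitrov's theorem [Di] makes this unconditional in restricted ranges of slopes.
* For non-reciprocal $t^Nc(1/t)+d(t)$, the general irreducibility thresholds are exponential in the sum of the squares of the coefficients. They are due to Filaseta, Ford and Konyagin [FFK] and, with a better bound under a "robustness" hypothesis, to Sawin, Shusterman and Stoll [SSS].

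### New results

Call an edge of the Newton polytope of $F$ *cyclotomic* if all roots of its one-variable edge polynomial are roots of unity. Let $\mathcal E(F)$ be the finite set of primitive vectors parallel to an edge. **When $r=2$, we use only the non-cyclotomic edges in this definition.**

**Theorem A.** *There are a finite set $\Omega$ and numbers $\lambda_0,\delta>0$, depending on $F$, such that $a$ is explained by some $M\in\Omega$ whenever*
$$\lambda(a)\ge\lambda_0\quad\text{and}\quad|\langle c,a\rangle|\ge\lambda(a)^{-\delta}|a|\ \text{ for all }c\in\mathcal E(F).\tag{1}$$
*In particular:*

1. *The conjecture holds on every closed cone that meets the hyperplanes $c^\perp$, $c\in\mathcal E(F)$, only at $0$.*
2. *All but $O(X^{r-\delta'})$ vectors with $|a|\le X$ are explained, for some $\delta'>0$.*
3. *The conjecture is true when $r=2$ and all edges of $F$ are cyclotomic.*

**Corollary.** *The following hold unconditionally.*

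1. *For a fixed one-cusped hyperbolic 3-manifold, the trace field of the hyperbolic $p/q$ Dehn filling has degree $\asymp\max(|p|,|q|)$.*
2. *The polynomial $(t^b+t^{-b}-t^a-t^{-a}-1)^{\rm nc}$ is irreducible whenever $\max(|a|,|b|)/\gcd(a,b)$ is sufficiently large.*

The vectors $(1,N)$ usually violate (1). They give the polynomials with large gaps, including the reciprocal families excluded in [SSS].

**Theorem B.** *Let $r=2$. For every $F$, the set $\Omega$ can be chosen to explain $(1,N)$ for all but $O_F(\log\log X)$ integers $1\le N\le X$.*

For the last result, put $\tilde c=t^{\deg c}c(1/t)$. As in [SSS], a pair $(c,d)$ is *Capellian* if $-d(t)/c(1/t)$ is a $p$th power for some prime $p$, or $-4$ times a fourth power, in $\mathbb Q(t)$.

**Theorem C.** *Let $c,d\in\mathbb Z[t]$ form a non-Capellian pair with $c(0)d(0)\ne0$, $\gcd_{\mathbb Z[t]}(\tilde c,d)=1$ and $c\ne\pm d$. Let $\Delta=1+\deg c+\deg d$, and let $w$ be the sum of the squares of the coefficients of $c$ and $d$. Then $(t^Nc(1/t)+d(t))^{\rm nc}$ is irreducible for all $N\ge C\Delta^3w^{25}$, where $C$ is an absolute constant.*

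The threshold in [SSS] is $\Delta2^w$, for robust pairs only.

We do not prove the whole conjecture. It remains open for reciprocal $F$ and vectors very close to the hyperplanes in (1). Theorem C also does not reach the quadratic or logarithmic dependence on $w$ discussed in [SSS].

### Method

We first show that all large irreducible factors of $f=F(t^a)$ have nearly the same normalized power sums (§2). A suitable quotient $g_1^q/g_2^p$ of two factors then has a small logarithmic derivative. Integrality forces such a quotient to be cyclotomic (§3). Neither step distinguishes reciprocal from non-reciprocal factors.

Adding variables by Diophantine approximation goes back to Schinzel and [FFK]. The auxiliary construction in §2 is in the spirit of the Sprindžuk–Bombieri approach to Hilbert irreducibility. The passage from heights to traces follows the variational idea of Szpiro, Ullmo and Zhang. Section 3 rests on the classical Gauss congruences for power sums.

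**Notation.** We write $L(P)$ for the sum of the absolute values of the coefficients, $\mathrm h$ for the absolute logarithmic Weil height, $\mathrm m$ for the logarithmic Mahler measure, and $[t^k]$ for a coefficient. A root is *torsion* if it is a root of unity. The *width* of a Laurent polynomial in a variable is its largest exponent minus its smallest.

## 2. Heights and traces in a thin lift

Let $\theta\in\mathbb R^s$ and $0<\epsilon<1/2$. Call $P=\sum p_it^i$ *$(\theta,\epsilon)$-thin* if, whenever $p_i\ne0$, there is $b_i\in\mathbb Z^s$ with $|i\theta-b_i|\le\epsilon$. Its *lift* is
$$P_\theta(t,z)=\sum p_it^iz^{b_i},\qquad z=(z_1,\dots,z_s).$$
Thus $P_\theta(t,1)=P$. Adding an integer vector to $\theta$ amounts to a substitution $t\mapsto tz^b$, so in this section we may assume $\theta\in[0,1]^s$.

Throughout the section, $n\ge10$, and:

* $f=\sum f_it^i\in\mathbb Z[t]$ is thin, with $f_0\neq0$ and $\deg f\le n$;
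* $P\in\mathbb Z[t^{\pm1}]$ is thin, with exponents in $[-n,n]$;
* $\mathcal G$ is an irreducible factor of $f_\theta$.

Implied constants may depend on $s$.

Let $\mathcal O=\mathbb Q[z^{\pm1}]$. The extreme $t$-coefficients of $f_\theta$ are units of $\mathcal O$. We may therefore take $\mathcal G\in\mathcal O[t]$ monic, of degree $n'\ge1$, with unit constant term. Then $\mathcal B=\mathcal O[t]/(\mathcal G)$ is a domain, free of rank $n'$ over $\mathcal O$, in which $t$ is a unit. Let $y\in\mathcal B$ be the image of $P_\theta$.

**Lemma 1.** *The characteristic polynomial of $y$ has width at most $8\epsilon n$ in each $z_j$. If $A\in\mathbb Q[Y,z]$ has degree at most $I$ in $Y$ and at most $J$ in each $z_j$, then the norm of $A(y,z)$ has width at most $nJ+8\epsilon nI$ in each $z_j$.*

*Proof.* Take the absolute value on $\mathbb Q(z)$ attached to $z_j=0$ or to $z_j=\infty$, with $\log|z_j|=\mp1$, and extend it to an algebraic closure. Put $\rho=|z_j|^{\theta_j}$. Thinness gives $e^{-\epsilon}\le|z^{b_i}|\rho^{-i}\le e^\epsilon$.

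Let $t_l$ be the roots of $f_\theta$. The Gauss norm of radius $1/\rho$ is multiplicative. Comparing the norm of $f_\theta$ with its top term and with its constant term gives
$$\sum_l\log^+(\rho|t_l|)\le2\epsilon,\qquad\sum_l\log^+\frac1{\rho|t_l|}\le\epsilon.$$
Since $\log^+|P_\theta(t_l,z)|\le\epsilon+n\,\bigl|\log(\rho|t_l|)\bigr|$, we get $\sum_l\log^+|P_\theta(t_l,z)|\le4\epsilon n$. The same bound holds for the subsum over the roots of $\mathcal G$. Applying it at both $z_j=0$ and $z_j=\infty$ proves both claims. ∎

A nonzero element of $\mathcal O$ vanishes at $z=1$ to order at most the sum of its widths. This turns Lemma 1 into a zero estimate.

**Lemma 2.**

(a) *If $\mathcal G\nmid P_\theta$, then $\deg\gcd(P,\mathcal G(t,1))\le8s\epsilon n$.*

(b) *If $\mathcal G^2\nmid f_\theta$, every root of $\mathcal G(t,1)$ of degree greater than $8s\epsilon n$ over $\mathbb Q$ is a simple root of $f$.*

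(c) *If $\mathcal G$ is not cyclotomic, then $\mathcal G(t,1)$ has $O_{s,L(f)}(\epsilon n)$ torsion roots, counted with multiplicity. The hypothesis holds if $\mathcal G(t,1)$ has a non-torsion root.*

*Proof.* (a) At $z=1$, the corank of multiplication by $y$ is the degree of the gcd. So the nonzero norm of $y$ vanishes at least to that order. Apply Lemma 1.

(b) Apply (a) to $P=tf'$, whose lift is $t\,\partial f_\theta/\partial t$.

(c) Let $\Pi$ be the product of the primes up to $L(f)$. Mann's theorem [Ma] says that in a minimal vanishing rational combination of at most $L(f)$ roots of unity, all ratios of these roots have order dividing $\Pi$. So each torsion root of $f$ is a root of some $t^{\Pi(i-j)}-1$ with $f_if_j\ne0$ and $i\ne j$.

We may assume $2\Pi\epsilon<1/2$. These binomials are then $(\theta,2\Pi\epsilon)$-thin, and $\mathcal G$ does not divide their lifts. Apply (a) with $\Pi n$ in place of $n$, and recall that a nonzero root has multiplicity less than the number of terms of $f$.

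Finally, if $\mathcal G$ divides a nonzero $t^iz^b-1$, then $i\ne0$ because $n'\geq1$. In that case all roots of $\mathcal G(t,1)$ are torsion. ∎

Let $K\ge1$. Call a root of $\mathcal G(t,1)$ *large* if its degree over $\mathbb Q$ is at least $n/K$.

**Proposition 3.** *Suppose that $\mathcal G^2\nmid f_\theta$, that $\epsilon\ge1/n$, and that $L(f),L(P)\le n^2$. Suppose that all but at most $\epsilon^{1/2}n$ roots of $\mathcal G(t,1)$, counted with multiplicity, are large. Then any two large roots $\alpha,\beta$ satisfy*
$$\mathrm h(P(\alpha))-\mathrm h(P(\beta))=O(K^3\epsilon^{1/2}\log n).$$

*Proof.* A large root has $n\,\mathrm h(\alpha)\le K\log L(f)$, so $\mathrm h(P(\alpha))\ll K\log n$. We may thus assume $20sK\epsilon^{1/2}\le1$. By Lemma 2(b), large roots are simple roots of $f$.

Let $R\in\mathbb Z[Y,z]$ be the primitive irreducible polynomial with $R(y,z)=0$. Put $e=\deg_YR$ and $d_j=\deg_{z_j}R$. The characteristic polynomial of $y$ is a unit of $\mathcal O$ times $R^{n'/e}$. Since $n'\ge n/K$, Lemma 1 gives $d_j\le8K\epsilon e$. We shall compare $\mathrm h(P(\alpha))$ with
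$$\mu=\mathrm m(R)/e.$$

*Step 1: the branch through a large root $\alpha$.* Substitute $t=\alpha(1+\tau)$ and $z_j=1+w_j$. The equation $f_\theta=0$ becomes
$$\Phi(\tau,w)=\sum_i\gamma_i(1+\tau)^i(1+w)^{b_i}=0,\qquad\gamma_i=\frac{f_i\alpha^i}{\alpha f'(\alpha)}.$$
We have $\Phi(0,0)=0$ and $\Phi_\tau(0,0)=1$. So there is a unique solution $\tau(w)\in\mathbb Q(\alpha)[[w]]$ with $\tau(0)=0$, and this branch lies on $\mathcal G=0$. Let $y(w)$ be the value of $P_\theta$ along it.

For a place $v$ of $\mathbb Q(\alpha)$, let $\Gamma_v$ be the maximum of $|\alpha|_v^{n}$, $|\alpha|_v^{-n}$ and the $|\gamma_i|_v$, multiplied by $n$ if $v$ is archimedean. The projective point $(\alpha f'(\alpha):f_0:\dots:f_n\alpha^n)$ has height at most $n\,\mathrm h(\alpha)+3\log n$. Hence, with the usual weights on places,
$$\sum_v\log\Gamma_v\ll K\log n.$$

We claim that there is $C=C(s)\geq 3$ such that, on the polydisc of radius $\Gamma_v^{-C}$, the series $y(w)-P(\alpha)$ has Gauss norm at most $1$ for finite $v$, and supremum at most $1/n$ for archimedean $v$.

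For finite $v$, choose $\pi$ with $|\pi|_v=1/\Gamma_v$. The polynomial $\pi^{-1}\Phi(\pi\tau',\pi^2w')$ has integral coefficients, and its coefficient of $\tau'$ is $1$. So $\tau$ is an integral power series in $w'$, and the coefficients of $y$ as a series in $w'$ are bounded by $\Gamma_v$. One more scaling by $\pi$ proves the claim.

For archimedean $v$, we have $|\Phi|\ll\Gamma_v$ when $|\tau|,|w|\le1/n$. By Cauchy's estimates, $\Phi=\tau+O(\Gamma_v^3(|\tau|^2+|w|))$ on half that polydisc. By Rouché's theorem, $\tau(w)$ is holomorphic and bounded by $1/n$ on a polydisc of radius $\Gamma_v^{-O(1)}$. There $|y(w)|\ll\Gamma_v^3$, and the Schwarz lemma proves the claim.

*Step 2: linear equations for the multiples of $R$.* Let $J\to\infty$ with everything else fixed, and put
$$I=\lceil\epsilon^{-1/2}J\rceil,\qquad T=\lceil sK(J+8\epsilon I)\rceil\ll KJ.$$
Let $E$ be the space of $A\in\mathbb Q[Y,z]$ with $\deg_YA<I$ and $\deg_{z_j}A<J$. Let $E_0\subset E$ consist of the multiples of $R$. Then
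$$\dim E_0\sim IJ^s,\qquad\operatorname{codim}E_0\le eJ^s+IJ^{s-1}\sum_jd_j=eJ^s\bigl(1+O(K\epsilon^{1/2})\bigr).\tag{2}$$

We claim that $A\in E$ lies in $E_0$ if and only if all coefficients of $A(y(w),1+w)$ of total degree at most $T$ vanish. Necessity is clear. Conversely, if these coefficients vanish, they also vanish on all the conjugate branches, of which there are at least $n/K$. The norm of $A(y,z)$ then vanishes at $z=1$ to order greater than $s(nJ+8\epsilon nI)$. By Lemma 1 it is zero. Since $\mathcal B$ is a domain, $A(y,z)=0$, and so $R\mid A$.

Thus these coefficients, viewed as linear forms in $A$, together with their Galois conjugates, span the annihilator of $E_0$ over $\overline{\mathbb Q}$. Use the monomial basis of $E$, with Euclidean norms at archimedean places. By Step 1 and Cauchy's estimates, each nonzero such form has height at most
$$I\,\mathrm h(P(\alpha))+O(TK\log n+I/n+\log I)=I\bigl(\mathrm h(P(\alpha))+O(K^2\epsilon^{1/2}\log n)\bigr).\tag{3}$$

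*Step 3: a lower bound for the height.* The height of $E_0$ is the logarithm of the covolume of $E_0\cap\mathbb Z[Y,z]$. It equals the height of the annihilator, which is at most the sum of the heights of any basis of the annihilator [BG, §2.8]. So it is at most $\operatorname{codim}E_0$ times (3).

By Gauss's lemma, the lattice $E_0\cap\mathbb Z[Y,z]$ has a basis consisting of monomial multiples of $R$. Orthogonalize this basis in lexicographic order. Each resulting vector is $RS$, where $S$ is a real polynomial with lexicographically leading coefficient $1$. Hence
$$\log\|RS\|_2\ge\mathrm m(R)+\mathrm m(S)\ge\mathrm m(R).$$
The height of $E_0$ is therefore at least $\mathrm m(R)\dim E_0$. Comparing the two bounds and using (2), we obtain
$$\mathrm h(P(\alpha))\ge\mu-O(K^2\epsilon^{1/2}\log n)\tag{4}$$
for every large root $\alpha$. In particular $\mu\ll K\log n$.

*Step 4: averaging.* The inequality $|S(1)|\le2^{\deg S}\exp\mathrm m(S)$, applied in each $z_j$, gives $\mathrm m(R(Y,1))\le\mathrm m(R)+\sum_jd_j$. Also $\mathrm m(R(Y,1))$ is at least the sum of the heights of the roots of $R(Y,1)$. Hence
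$$\sum_{\mathcal G(\beta,1)=0}\bigl(\mathrm h(P(\beta))-\mu\bigr)\le8sK\epsilon n.$$
By (4) and the hypothesis on the roots that are not large, the negative terms in this sum have total size $O(nK^2\epsilon^{1/2}\log n)$. The conjugates of a large root $\alpha$ give at least $n/K$ equal terms. So $\mathrm h(P(\alpha))\le\mu+O(K^3\epsilon^{1/2}\log n)$. Together with (4), this proves the proposition. ∎

Write $\operatorname{av}_\alpha P=(\deg\alpha)^{-1}\sum P(\alpha')$, where $\alpha'$ runs over the complex conjugates of $\alpha$ over $\mathbb Q$.

**Corollary 4.** *In Proposition 3, suppose also that $L(P)\le n$, and that $|P|\le H$ at all conjugates of $\alpha$ and $\beta$, where $1\le H\le n$. Then*
$$\operatorname{av}_\alpha P-\operatorname{av}_\beta P=O(HK^3\epsilon^{1/4}\log n).$$
*The same holds if we omit from each sum at most $\epsilon^{1/2}n$ conjugates, forming a set stable under complex conjugation. No bound on $P$ is needed at the omitted conjugates.*

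*Proof.* Put $C=\lceil2H\epsilon^{-1/4}\rceil$ and consider $\mathrm h(C+P(\alpha))-\mathrm h(C-P(\alpha))$. The finite places cancel. Before division by $\deg\alpha$, a retained conjugate contributes $2\operatorname{Re}P(\alpha')/C+O(\epsilon^{1/2})$, and an omitted one contributes $O(\log C)$. So the difference equals
$$\frac2C\operatorname{av}_\alpha P+O(K\epsilon^{1/2}\log n).$$
Now apply Proposition 3 to $C+P$ and to $C-P$. ∎

## 3. An irreducibility criterion

The next lemma shows that the logarithmic derivative of a non-cyclotomic rational function cannot grow gradually. If it starts small, it must jump.

**Lemma 5.** *Let $n$ be large, $Q$ an integer, and $1\le Q,Z\le n$. Let $u=U/V$, where $U,V\in\mathbb Z[t]$ have degree at most $n^2$ and $U(0)V(0)\ne0$. Suppose that, up to and including degree $Q$, the Taylor coefficients of $u/u(0)$ are integers and those of $tu'/u$ are bounded by $Z$. Suppose also that $u$ has a non-torsion zero or pole in $\mathbb C^*$.*

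*Then there are $k>Q$ and a nonzero $\gamma\in(U(0)V(0))^{-1}\mathbb Z$ such that, for every $f\in\mathbb Z[t]$,*
$$[t^j]\Bigl(f\,\frac{tu'}u\Bigr)=O\bigl(L(f)Zn^{o(1)}\bigr)+\begin{cases}0,&j<k,\\ f(0)k\gamma,&j=k.\end{cases}$$

*Proof.* There are integers $m_d$ with
$$u/u(0)\equiv\Psi:=\prod_{d\le Q}(1-t^d)^{m_d}\pmod{t^{Q+1}}.$$
For all $j\geq1$ we have $[t^j](t\Psi'/\Psi)=-\sum_{d\mid j,\ d\le Q}dm_d$. Möbius inversion and the divisor bound give $|dm_d|\le Zn^{o(1)}$. By the divisor bound again, all coefficients of $t\Psi'/\Psi$ up to degree $n^3$ are bounded by $Zn^{o(1)}$.

The rational function $u/(u(0)\Psi)$ is nonconstant and has degree at most $n^2+\sum d|m_d|\le n^3$. It therefore equals $1+\gamma t^k+\cdots$, with $\gamma\ne0$ and $Q<k\le n^3$. The integral series $V(0)U-U(0)V\Psi$ has first nonzero coefficient $U(0)V(0)\gamma$. Finally,
$$tu'/u\equiv t\Psi'/\Psi+k\gamma t^k\pmod{t^{k+1}}.$$
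Multiplying by $f$ proves the lemma. ∎

For $f=\sum f_it^i\in\mathbb Z[t]$ with $f_0\ne0$, and $k\ge1$, put $P_k=\sum_{i\ge k}f_it^{i-k}$. At a root $\alpha$ of $f$ we also have $P_k(\alpha)=-\sum_{i<k}f_i\alpha^{i-k}$. Use the first expression when $|\alpha|_v\le1$ and the second otherwise. This shows that
$$P_k(\alpha)\text{ is an algebraic integer and }|P_k(\alpha)|\le L(f).\tag{5}$$
If $g$ is the minimal polynomial of $\alpha$ and $D=\deg g$, then
$$[t^k]\Bigl(f\frac{tg'}g\Bigr)=D\operatorname{av}_\alpha P_k,\qquad[t^k]\frac{tg'}g=-D\operatorname{av}_\alpha t^{-k}.\tag{6}$$

**Proposition 6.** *Fix $L$, $s_0$ and $0<\eta\le1/2$, and put $\sigma=\eta/200$. Let $n$ be a sufficiently large integer and $m=\lceil n^{1-\sigma}\rceil$. Let $f\in\mathbb Z[t]$ satisfy $f_0\ne0$, $\deg f\le n$ and $L(f)\le L$. Assume:*

**(T)** *For every root $\alpha$ of $f$, the number $f_0\alpha^{-m}$ is an algebraic integer of absolute value at most $L$.*

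*Then every non-torsion root of $f$ has degree at least $n^{1-3\sigma}$. Assume in addition:*

**(L)** *For each $1\le k\le n$ there is $\theta\in\mathbb R^s$, with $s\le s_0$, such that $f$ and $t^k$ are $(\theta,n^{-\eta})$-thin, and some irreducible factor $\mathcal G$ of $f_\theta$, of multiplicity one, vanishes at $(\alpha,1)$ for all non-torsion roots $\alpha$ of $f$.*

*Then $f^{\rm nc}$ is irreducible or constant.*

*Proof.* Put $Q=\lfloor n^{1-2\sigma}\rfloor$. Let $g\in\mathbb Z[t]$ be a primitive, irreducible, non-cyclotomic factor of $f$, of degree $D$. By (T), the coefficient of $t^k$ in $g/g(0)$ has $\ell$-adic valuation at least $-(k/m)v_\ell(f_0)$, for every prime $\ell$. For $k\le Q$ this exceeds $-1$. So $g/g(0)$ has integer coefficients up to degree $Q$.

By (5), (6) and (T), all coefficients of $ftg'/g$, and the first $Q$ coefficients of $tg'/g$, are bounded by $LD$. Lemma 5 with $u=g$ gives $Q\ll Dn^{o(1)}$. This proves the first assertion.

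Now assume (L), and take $K=n^{3\sigma}$ and $\epsilon=2n^{-\eta}$. By Lemma 2, the non-torsion roots are simple, and the hypotheses of Proposition 3 hold for each lift in (L). Note that $P_k$ is $(\theta,\epsilon)$-thin for the lift belonging to $k$.

Suppose that $g_1,g_2$ are distinct primitive non-cyclotomic irreducible factors, with roots $\alpha_1,\alpha_2$ and degrees $D_1\le D_2$. Corollary 4 gives
$$\operatorname{av}_{\alpha_1}P-\operatorname{av}_{\alpha_2}P=O(n^{-40\sigma})\tag{7}$$
for $P=P_k$ with $k\le n$, and for $P=t^{-k}$ with $k\le Q$.

We claim that there are integers $0\le p,q\le n^{5\sigma}$, not both zero, with
$$qD_1-pD_2=O(n^{1-5\sigma}),\qquad g_1(0)^qg_2(0)^p=O(1).\tag{8}$$
If $|g_1(0)g_2(0)|=1$, this is Dirichlet's approximation theorem for $D_1/D_2$.

Otherwise choose a prime $\ell\mid g_1(0)g_2(0)$, and put $p=v_\ell(g_1(0))$ and $q=v_\ell(g_2(0))$. These integers are bounded. Let $f_*$ be the prime-to-$\ell$ part of $f_0$, and let $C=\lceil2L\epsilon^{-1/4}\rceil$. By (T), the only finite places that contribute to the height of $C+f_*\alpha_i^{-m}$ lie above $\ell$. Therefore
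$$\mathrm h(C+f_*\alpha_i^{-m})=\log C+O(\epsilon^{1/4})+\frac m{D_i}v_\ell(g_i(0))\log\ell.$$
Proposition 3 gives $mp/D_1-mq/D_2=O(n^{-40\sigma})$. Multiplying by $D_1D_2/m\le n^{1+\sigma}$ proves (8).

Put $u=g_1^q/g_2^p$. By (6), (7) and (8), all coefficients of $ftu'/u$, and the first $Q$ coefficients of $tu'/u$, are $O(n^{1-5\sigma})$. Also $u/u(0)$ is integral up to degree $Q$. Lemma 5 now produces a coefficient of $ftu'/u$ of size $\gg Q$, a contradiction. ∎

## 4. Proof of Theorem A

Normalize $F$ to have coprime integer coefficients. Implied constants may now depend on $F$. Let $f_a$ be $F(t^a)$, multiplied by a power of $t$ so that it is a polynomial with nonzero constant term. When $\lambda(a)$ is large, $f_a$ has the same nonzero coefficients as $F$.

Up to a monomial change of variables, $F_M$ depends only on the lattice $\Lambda=M\mathbb Z^r$, so we also write $F_\Lambda$. No irreducible factor of $F_\Lambda$ is cyclotomic, since each component of $F_\Lambda=0$ maps onto $F=0$ under an isogeny. The next lemma is standard Kummer theory.

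**Lemma 7.** *There is an integer $Q_0\ge1$ such that $F_\Lambda$ and $F_{\Lambda+Q_0\mathbb Z^r}$ have the same number of irreducible factors for every $\Lambda$ of finite index.*

*Proof.* Let $k$ be the function field of $F=0$ over $\mathbb Q$, and let $\omega$ be the number of its roots of unity. The $x_i$ are multiplicatively independent in $k^*$. Since $k^*$ is free modulo torsion, the group they generate has finite index $e$ in its division group in $k^*$. Put $Q_0=e\omega$.

If $x^c$ is an $N$th power in $k(\mu_N)$, then $x^{\omega c}$ is an $N$th power in $k$ [S3, Theorem 2], and hence $Q_0c\equiv0\pmod N$. By Kummer duality, the Galois group of $k(\mu_N,x^{1/N})$ over $k(\mu_N)$ contains $(\mu_N^r)^{Q_0}$.

The irreducible factors of $F_\Lambda$ correspond to the Galois orbits in the fibre over $x$ of the isogeny attached to $\Lambda$. Taking $N\mathbb Z^r\subset\Lambda$, we see that these orbits are stable under the $Q_0$th powers in its kernel. They are therefore the full preimages of the orbits for $\Lambda+Q_0\mathbb Z^r$. ∎

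Call $a$ *stable* for $F$ if $F_\Lambda$ is irreducible for every finite-index lattice $\Lambda$ containing $a$. By Lemma 7 it suffices to test $\Lambda=\mathbb Za+Q_0\mathbb Z^r$. Stability therefore depends only on $a$ modulo $Q_0$.

**Lemma 8.** *Let $a$ be stable, with $\lambda=\lambda(a)$ large, and let $k\in\mathbb Z$. There is $\theta\in\mathbb R^{r-1}$ such that $f_a$ and $t^k$ are $(\theta,O(\lambda^{-1/2}))$-thin, and $(f_a)_\theta$ is irreducible and not cyclotomic.*

*Proof.* The orthogonal projection of $\mathbb Z^r$ to $a^\perp$ is the dual lattice of $\mathbb Z^r\cap a^\perp$. By Mahler's transference theorem, all its successive minima are $O(1/\lambda)$. So there are $b_1,\dots,b_{r-1}\in\mathbb Z^r$, linearly independent modulo $a$, with $b_j=\theta_ja+O(1/\lambda)$ for some real $\theta_j$.

By Dirichlet's theorem, we can multiply each pair $(b_j,\theta_j)$ by a positive integer at most $\lambda^{1/2}$ so that $k\theta_j$ is within $\lambda^{-1/2}$ of an integer. This gives the thinness. The lift is a monomial times $F_M$, where $M$ has columns $a,b_1,\dots,b_{r-1}$. It is irreducible by stability. ∎

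**Proposition 9.** *There are $\lambda_0,\delta>0$ such that $f_a^{\rm nc}$ is irreducible for every stable $a$ satisfying (1).*

*Proof.* We have $\mathrm m(F)>0$ by [Bo], and $\mathrm m(f_a)\to\mathrm m(F)$ as $\lambda(a)\to\infty$ by [La]. So $f_a^{\rm nc}$ is nonconstant when $\lambda(a)$ is large.

Put
$$\kappa=\frac1{2r+2},\qquad\eta=\frac\kappa5,\qquad\sigma=\frac\eta{200},\qquad\delta=\frac\sigma2.$$
For sufficiently large $R$, let $\mathcal A_R$ be the set of stable $a$ with $\lambda(a)\ge R$ and
$$|\langle c,a\rangle|/|a|\ge R^{-\delta}-|a|^{-\kappa/2}\quad\text{for all }c\in\mathcal E(F).\tag{9}$$
A stable vector satisfying (1) lies in $\mathcal A_{\lambda(a)}$. We fix $R$ and prove the assertion on $\mathcal A_R$ by induction on $|a|$.

Note that $|a|\ge\lambda(a)\ge R$, so (9) implies $|\langle c,a\rangle|\ge\frac12|a|^{1-\delta}$. We apply Proposition 6 to $f=f_a$, with $L=2L(F)$ and with $n$ a fixed large multiple of $|a|$.

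*Verification of (T).* Consider the vertex of the Newton polytope at which $\langle\cdot,a\rangle$ is smallest. Suppose first that all primitive edge vectors $c$ leaving it satisfy $\langle c,a\rangle\ge\frac12|a|^{1-\delta}$. Then every nonconstant term of $f$ has exponent $\gg|a|^{1-\delta}$, and hence at least $m$. So $f_0\alpha^{-m}=-P_m(\alpha)$, and (5) gives (T).

Otherwise $r=2$, and some cyclotomic edge at this vertex has $0<\langle c,a\rangle<\frac12|a|^{1-\delta}$. The monomials off this edge then give exponents at least $m'\gg n$. Thus
$$f\equiv f_0\prod_{i=1}^e\bigl(1-\zeta_it^{\langle c,a\rangle}\bigr)\pmod{t^{m'}},$$
with $e=O(1)$ and roots of unity $\zeta_i$. Let $\alpha$ be a root with $|\alpha|_v<1$.

* If $v$ is finite, the product is a unit at $\alpha$. So $|f_0|_v\le|\alpha|_v^{m'}\le|\alpha|_v^m$.
* If $v$ is archimedean, then $(1-|\alpha|)^e\le L|\alpha|^{m'}$. So $1-|\alpha|\ll(\log n)/n$ and $|\alpha|^{-m}\le2$.

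This proves (T).

*Verification of (L).* If $R>|a|^{\kappa/2}$, Lemma 8 gives (L) directly. Assume therefore that $R\le|a|^{\kappa/2}$, and fix $k$.

By Dirichlet's theorem there is an integer $1\le j\le|a|^{1/2}$ such that, for $\theta=j/|a|$, both $\theta k$ and all coordinates of $\theta a$ are within $|a|^{-\kappa}$ of integers. Let $b$ be the integer vector nearest to $\theta a$, and put
$$a'=a-Q_0b=(1-Q_0\theta)a+O(|a|^{-\kappa}).$$
Then $|a'|\le|a|-Q_0j+Q_0|a|^{-\kappa}<|a|$. We check that $a'\in\mathcal A_R$.

* It is stable, because $a'\equiv a\pmod{Q_0}$.
* For $0<|c|<R$ we have $|\langle c,a'\rangle|\ge\frac12-O(R|a|^{-\kappa})>0$. So $\lambda(a')\ge R$.
* We have $a'/|a'|-a/|a|=O(|a|^{-1-\kappa})$, while $|a'|^{-\kappa/2}-|a|^{-\kappa/2}\gg|a|^{-1-\kappa/2}$. So (9) holds for $a'$.

By induction, $f_{a'}^{\rm nc}$ is irreducible.

Let $\mathcal F(t,z)=F(t^az^b)$. Up to monomials, $\mathcal F$ is the lift of $f_a$ for $\theta$, and $\mathcal F(t,zt^{-Q_0})$ is the lift of $f_{a'}$ for $\theta/(1-Q_0\theta)$. In both cases the thinness parameter is $O(n^{-\kappa})$.

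Let $\mathcal G$ be an irreducible factor of $\mathcal F$ such that $\mathcal G(t,1)$ has a non-torsion root. It is not cyclotomic, and its $t$-width is at least $n^{1-3\sigma}$ by the first part of Proposition 6. The linear form $(i,l)\mapsto l-\theta i$ varies by $O(n^{-\kappa})$ on the Newton polygon of $\mathcal F$, and hence on that of $\mathcal G$. Since
$$i-Q_0l=(1-Q_0\theta)i-Q_0(l-\theta i),$$
the polynomial $\mathcal G^*=\mathcal G(t,zt^{-Q_0})$ has $t$-width at least $\frac13n^{1-3\sigma}$. By Lemma 2(c), only $O(n^{1-\kappa})$ roots of $\mathcal G^*(t,1)$ are torsion. So $\mathcal G^*(t,1)$ contributes a non-cyclotomic factor to $f_{a'}$.

Since $f_{a'}^{\rm nc}$ is irreducible, there is only one such $\mathcal G$, and it has multiplicity one. This is (L), and Proposition 6 completes the induction. ∎

*Proof of Theorem A.* Let $\Omega$ contain a basis matrix for each lattice between $Q_0\mathbb Z^r$ and $\mathbb Z^r$. Given $a$, take $M\in\Omega$ for the lattice $\mathbb Za+Q_0\mathbb Z^r$, and write $a=Mb$. By Lemma 7, $b$ is stable for every irreducible factor $P$ of $F_M$.

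We have $|b|\asymp|a|$ and $\lambda(b)\asymp\lambda(a)$. Under multiplication, Newton polytopes add and face polynomials multiply. So each vector in $\mathcal E(P)$ is parallel to $M^{\mathsf T}c$ for some $c\in\mathcal E(F)$. After decreasing $\delta$ and increasing $\lambda_0$, condition (1) lets us apply Proposition 9 to each of the finitely many $P$. Thus each $P(t^b)^{\rm nc}$ is irreducible.

Coprimality follows from the theorem of Bombieri and Zannier [S4, Appendix; BMZ, Theorem 1.6]: if $P_1,P_2$ are coprime and $\lambda(b)$ is sufficiently large, every common nonzero root of $P_1(t^b)$ and $P_2(t^b)$ is torsion.

Assertions 1 and 3 are immediate. For assertion 2, only $O(X^{r-1/2})$ vectors have $\lambda(a)\le X^{1/(2r)}$. Any other vector violating (1) has $|\langle c,a\rangle|\le X^{1-\delta/(2r)}$ for some $c\in\mathcal E(F)$. ∎

*Proof of the Corollary.* 1. Let $A$ be the $A$-polynomial of the manifold, and put $a=(-q,p)$, so that $\lambda(a)=|a|$. Garoufalidis and Jeon reduce the assertion to showing that every non-cyclotomic irreducible factor of $A(t^a)$ has degree $\asymp|a|$ [GJ, Theorems 2.4 and 2.5].

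All edges of $A$ are cyclotomic [CCGLS; GJ, Theorem 2.2]. By the proof above, for large $|a|$ each such factor is $P(t^b)^{\rm nc}$, where $b$ is stable for $P$, and $P$ lies in a finite set of non-cyclotomic irreducible polynomials with cyclotomic edges. Such a $P$ has a two-dimensional Newton polygon, so $P(t^b)$ has width $\asymp|a|$. By Lemmas 8 and 2(c), only $O(|a|^{1/2})$ of its roots are torsion.

2. The curve $F=y+y^{-1}-x-x^{-1}-1=0$ is smooth in the torus and has squarefree edge polynomials. The same then holds for every $F_M$. The closure of $F_M=0$ in the associated toric surface is a smooth ample curve, so it is connected and hence irreducible. Thus every vector is stable. Since $\mathcal E(F)$ is empty, Proposition 9 applies. ∎

## 5. Proof of Theorem B

Here (T) can fail, because some roots stay away from the unit circle. We cancel these roots by comparing two different values of $N$.

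Write $N=N_0+Q_0N_1$ with $0\le N_0<Q_0$. The lattice $\mathbb Z(1,N)+Q_0\mathbb Z^2$ has basis $(1,N_0),(0,Q_0)$, in which $(1,N)$ has coordinates $(1,N_1)$. As in the proof of Theorem A, it therefore suffices to count, for each $F$, the *bad* $N$: those for which $(1,N)$ is stable but $F(t,t^N)^{\rm nc}$ is reducible.

If $F$ has $y$-width zero, there are none. Otherwise normalize
$$F=B(x)+\sum_{j=1}^dF_j(x)y^j,\qquad B\in\mathbb Z[x],\quad b_0=B(0)\ne0,\quad F_j\in\mathbb Z[x^{\pm1}].$$
For large $N$,
$$f=F(t,t^N)=B+b_1t^{k_N}+\text{higher terms},$$
where $b_1\ne0$ is fixed and $k_N\asymp N$ is strictly increasing in $N$.

It suffices to show that $[X,X^{1.01}]$ contains $O(1)$ bad $N$ for large $X$. Let $N$ be bad and in this interval, and put $Q=\lfloor X^{0.95}\rfloor$.

*Step 1: traces.* If $f(\alpha)=0$, then $\alpha^N$ is a root of the nonzero polynomial $F(\alpha,y)$. This has two consequences. First, a given non-torsion $\alpha$ occurs for at most $d$ values of $N$. Second, $N\mathrm h(\alpha)\ll\mathrm h(\alpha)+1$, so $\mathrm h(\alpha)\ll1/N$.

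Dobrowolski's theorem [Do] gives $\mathrm h(\alpha)\gg D^{-1}(\log3D)^{-3}$ for non-torsion $\alpha\neq0$ of degree $D$. So the non-torsion roots of $f$ have degree $\gg N/(\log N)^3$. By Lemmas 8 and 2 they are simple, and there are $O(N^{1/2})$ torsion roots. Corollary 4 applies with $n=\deg f$, $\epsilon\asymp N^{-1/2}$ and $K\ll(\log N)^3$. For bounded $H$, its error term is $O(N^{-1/9})$.

For each bad $N$ choose a primitive non-cyclotomic irreducible factor $g$, and put $c_N=\deg g/\deg f$. Apply Corollary 4 to $P_k$ and sum over the irreducible factors of $f$. By (6), coefficientwise,
$$f\,tg'/g=c_N\,tf'+O(X^{0.9}).\tag{10}$$

*Step 2: the type of $g$.* Let $v$ be $\infty$ or a prime dividing $b_0$. At other primes, $f$ has no roots in the open unit disc. Fix $0<\rho_v<1$ larger than the absolute values of all roots of $B$ in the open unit disc of $\mathbb C_v$. Call a root of $f$ *inner* if $|\alpha|_v<\rho_v$, and *outer* otherwise.

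On $|t|_v\le\rho_v$, the difference $f-B$ is exponentially small in $N$. By Rouché's theorem and its non-archimedean analogue, the inner roots match the roots of $B$ in the open unit disc, with multiplicity and with exponentially small error.

An outer root with $|\alpha|_v<1$ satisfies $|B(\alpha)|_v\ll|\alpha|_v^{k_N}$. The left side is $\gg1$ for finite $v$, and $\gg(1-|\alpha|)^{\deg B}$ for $v=\infty$. Hence every outer root satisfies
$$\log^+|1/\alpha|_v\ll(\log N)/N.\tag{11}$$

The *type* of $g$ records, for each such $v$ and each root $\xi$ of $B$ with $|\xi|_v<1$, how many inner roots of $g$ are close to $\xi$. There are $O(1)$ types.

For $1\le k\le Q$, the sums of the $(-k)$th powers of the roots of $f$ and of $B$ agree. The contributions of the inner roots differ by $o(1)$, because $Q=o(N)$. So the sum of $\alpha^{-k}$ over the complex outer roots of $f$ is $O(1)$. Apply Corollary 4 to $t^{-k}$, omitting the inner roots and using (11). This gives
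$$\sum_{g(\alpha)=0,\ \alpha\text{ outer}}\alpha^{-k}=O(X^{0.9}).\tag{12}$$

*Step 3: comparing two values.* Let $N<N^*$ be bad values in the interval whose chosen factors $g,g^*$ are coprime and have the same type. Write $f^*=F(t,t^{N^*})$ and $u_0=g/g^*$. Pair the inner roots of $g$ and $g^*$ according to their limits $\xi$. By (12), the first $Q$ coefficients of $tu_0'/u_0$ are $O(X^{0.9})$.

At a prime $\ell\mid b_0$, each paired factor $(1-t/\alpha)/(1-t/\alpha^*)$ is integral up to degree $Q$, since $\alpha-\alpha^*$ is exponentially small in $X$. By (11), the coefficients of $u_0/u_0(0)$ up to degree $Q$ then have $\ell$-adic absolute value at most $1+o(1)$. They are rational, and integral at all other primes, so they are integers. Thus Lemma 5 applies to $u_0$, with $n=X^2$ and $Z\ll X^{0.9}$.

By (10), the coefficient of $t^j$ in $ff^*\,tu_0'/u_0$ is $O(X^{0.9})$ for $j<k_N$. For $j=k_N$ it is
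$$c_Nb_0b_1k_N+O(X^{0.9}),$$
which has size $\gg X/(\log X)^3$. The index $k$ in Lemma 5 must therefore be $k_N$, and this coefficient also equals $b_0^2\gamma k_N+O(X^{0.91})$. Here $b_0^2\gamma\in\mathbb Z$. With $q=|b_0b_1|$, it follows that there is an integer $p_N\in[0,q]$ with
$$qc_N-p_N=O(X^{0.91}/N).\tag{13}$$

*Step 4: the contradiction.* Suppose that more than $3d$ bad values in the interval have the same type. Each irreducible non-cyclotomic polynomial divides at most $d$ of the polynomials $f$. So (13) holds for all these values except possibly the largest $d$.

Let $N$ be the smallest of them, and let $g_2$ be a non-cyclotomic irreducible factor of $f$ other than $g$. We can choose $N^*>N$ of the same type, satisfying (13), such that neither $g$ nor $g_2$ divides $f^*$. Put
$$u=(g/g^*)^q\,(B/f)^{p_N}(f^*/B)^{p_{N^*}}.$$
Then $u\equiv u_0^q\pmod{t^{Q+1}}$, and the numerator and denominator of $u$ have bounded constant terms. The orders of $u$ along $g$ and $g_2$ are $q-p_N$ and $-p_N$, which are not both zero. So Lemma 5 gives a coefficient of $Bff^*\,tu'/u$ of size $\gg X^{0.95}$.

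On the other hand, (10) and (13) show that all these coefficients are $O(X^{0.91})$. This contradiction proves Theorem B. ∎

## 6. Proof of Theorem C

Write $f=t^mA+B$, where $A=\tilde c$, $B=d$ and $m=N-\deg c$. Put $n=N\ge C\Delta^3w^{25}$. All implied constants in this section are absolute.

*Reduction.* By [SSS, Lemma 2.1], every root satisfies $\mathrm h(\alpha)\le(\log w)/(n-\Delta)$. By Dobrowolski's theorem, the non-torsion roots have degree at least $n/K$, with $K\ll(\log n)^4$. Every reciprocal irreducible factor of $f$ divides a fixed nonzero polynomial of degree at most $2\Delta$ [SSS, §1]. So all such factors are cyclotomic, and $f$ has at most $2\Delta^2$ torsion roots, counted with multiplicity.

By Ljunggren's criterion [SSS, Proposition 4.1], it suffices to show that every $G\in\mathbb Z[t]$ with $G(0)\ne0$ and $G\tilde G=f\tilde f$ is $\pm f$ or $\pm\tilde f$. Such a $G$ has degree $n$, and its squared coefficients sum to $w$. In particular $L(G)\le w$. Replacing $G$ by $\tilde G$ if necessary, we may assume that $G(\alpha)=0$ for a non-torsion root $\alpha$ of $f$.

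*Test functions.* For $-m<k<m-2\deg B$, put $T_k=ABt^k$. At any root $\beta$ of $f$,
$$T_k(\beta)=-A(\beta)^2\beta^{k+m}=-B(\beta)^2\beta^{k-m}.$$
Using the first expression when $|\beta|\le1$ and the second otherwise, we get $|T_k(\beta)|\le w^2$. Taking the residues of $T_kf'/f$ at $0$ and $\infty$ gives
$$\sum_{f(\beta)=0}T_k(\beta)=[t^{-k}]\bigl(mAB+t(A'B-AB')\bigr).\tag{14}$$

Choose an integer $1\le j\le\sqrt m$ with $jk/m$ within $m^{-1/2}$ of an integer. Then $f$ and $T_k$ are $(j/m,\epsilon)$-thin for $\epsilon=\Delta/\sqrt m$, and the lift of $f$ is $t^mz^jA+B$.

This lift is irreducible. Otherwise, by Capelli's theorem, $-B/(t^mA)$ would be a $p$th power or $-4$ times a fourth power. Since $t$, $A$ and $B$ are pairwise coprime, $p$ (respectively $4$) would divide $m$ and $\deg A$, and hence $N$. The pair $(c,d)$ would then be Capellian.

Corollary 4 and (14) now give
$$\operatorname{av}_\alpha T_k=\frac mn[t^{-k}](AB)+O\bigl(w^2\epsilon^{1/4}(\log n)^{13}\bigr).$$

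*Conclusion.* Write $G=\sum G_it^i$. For $2\Delta\le l<m$, all the indices $i-l$ lie in the permitted range for $k$. Since $G(\alpha)=0$, we have $\sum_iG_i\operatorname{av}_\alpha T_{i-l}=0$. Hence
$$\bigl|[t^l](GAB)\bigr|\ll w^3\Delta^{1/4}n^{-1/8}(\log n)^{13}\le n^{-1/200}(\log n)^{13}.$$
For large $C$, these integers vanish. So $GAB=U+t^mV$ with $\deg U,\deg V<2\Delta$.

The polynomial $AU-BV$ vanishes at $\alpha$ and has degree less than $3\Delta<\deg\alpha$, so it is zero. Therefore $GA^2B=Vf$. Since $f$ is coprime to $AB$, it divides $G$. The two polynomials have the same degree and the same Euclidean norm, so $G=\pm f$. ∎
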